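\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newenvironment{claimproof}
  {\begin{proof}\renewcommand{\qedsymbol}{$\triangleleft$}}{\end{proof}}

\newcommand{\MSO}{\ensuremath{\mathsf{MSO}}}
\newcommand{\CMSO}{\ensuremath{\mathsf{CMSO}}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Br}{\mathsf{B}}
\newcommand{\Pa}{\mathsf{P}}
\newcommand{\Fl}{\mathsf{F}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\sm}{\setminus}

\title{Definability Equals Recognisability for\\ Weighted Structures of Bounded Clique-Width}
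\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a converse of the Feferman--Vaught Theorem for monadic second-order logic with modulo counting (\CMSO): every recognisable class of graphs of bounded clique-width is definable in \CMSO. This was known for bounded tree-width [Boja\'nczyk, Pilipczuk, LICS 2016] and for bounded \emph{linear} clique-width [Boja\'nczyk, Grohe, Pilipczuk, LMCS 2021], where the general case was left open. The result extends to graphs with weights in a finite field, and to matroids of bounded branch-width that are representable over a finite field.

We derive it from a theorem on arbitrary symmetric submodular functions: if the branch-width is bounded, then a fixed \CMSO\ formula with set parameters defines a decomposition of bounded width. As an application, order-invariant \MSO\ and \CMSO\ have the same expressive power on every class of bounded clique-width.
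\end{abstract}

\section{Introduction}\label{sec:intro}

\emph{Compositionality} underlies much of what is known about logics on finite structures. Suppose that a structure $H\otimes J$ is glued from two parts that interact in a bounded way. Theorems of Feferman--Vaught type \cite{FV,Mak} provide, for a sentence $\varphi$, a finite set $\Delta$ of pairs of sentences with
\begin{equation}\label{eq:fv}
 H\otimes J\models\varphi\quad\iff\quad\bigvee_{(\alpha,\beta)\in\Delta}\big(H\models\alpha\ \text{ and }\ J\models\beta\big).
\end{equation}
For monadic second-order logic (\MSO), such equivalences yield the algorithmic meta-theorems for bounded tree-width and clique-width \cite{C1,CMR}. For first-order logic, they drive locality theorems. A recent instance is the rank-preserving Gaifman normal form of van Bergerem, Grohe, Lenz, and Schweikardt \cite{BGLS}, which rests on a version of \eqref{eq:fv} for a logic that can count modulo an integer and add up weights from a finite group.

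This raises the question of how far a logic can be extended before \eqref{eq:fv} breaks down. A class of structures is \emph{recognisable} if membership in it can be expressed as in \eqref{eq:fv}, where $\alpha$ and $\beta$ may now be arbitrary properties of the two parts (Section~\ref{sec:rec} gives the definition). Every class definable in \CMSO, the extension of \MSO\ by modulo counting, is recognisable. The converse fails in general, but Courcelle \cite{C1,C5} conjectured it for graphs of bounded tree-width, and Boja\'nczyk and Pilipczuk \cite{BP} proved this conjecture. The natural range of the question is the larger family of classes of bounded clique-width, whose members are precisely the graphs that can be assembled by gluing operations of bounded complexity. Boja\'nczyk, Grohe, and Pilipczuk \cite{BGP} settled the case of bounded \emph{linear} clique-width and asked for the general case. Campbell et al.\ later treated modular, split, and bi-join decompositions \cite{CGKKK}, and finitely representable matroids of bounded path-width \cite{CGKKO}.

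We answer the question of \cite{BGP}. On graphs of bounded clique-width, also with weights from a finite field, recognisability and \CMSO-definability coincide (Theorem~\ref{thm:rec}). Hence, on these structures, no logic satisfying \eqref{eq:fv} can express more than \CMSO. The same holds for finitely representable matroids of bounded branch-width (Corollary~\ref{cor:matroid}).

The obstacle is well known. A recognisable property can be checked by an automaton running on a decomposition, but a formula sees only the structure and has to define the decomposition first. Our main result (Theorem~\ref{thm:main}) does this for every symmetric submodular function of bounded branch-width. The formula needs no information beyond comparisons of values of the function with constants.

The proof raises the connectivity one unit at a time. Suppose that every separation of order less than $j$ has a side of small path-width. Among the sets of order $j$, we single out the \emph{cores}, from which no negligible part can be peeled off. The cores that overlap no other core form a definable laminar family. The main step shows that, after cutting along this family, every separation of order $j$ has a side of small path-width as well. After boundedly many rounds, only pieces of bounded path-width are left. These are handled by a second induction, based on the observation that the partial order describing their minimum cuts has few mutually incomparable two-element chains. We use neither the results of \cite{BP,BGP} nor Simon's Factorisation Theorem, on which their proofs rely.

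Several ingredients come from earlier work. Peeling is a variant of the sequential separations and full closures of Oxley, Semple, and Whittle \cite{OSW} and Clark and Whittle \cite{CW}, and overlapping cores behave like their flowers. Keeping the separations that cross no others goes back to Cunningham and Edmonds \cite{CE}. Connectivity up to small sides is used in \cite{GGRW}, titanic sets in \cite{RS,HO}, and the partial order of minimum cuts in \cite{PQ}. Modulo counting is used to address the nodes of a laminar family in \cite{CGKKK}.

Section~\ref{sec:prelim} fixes the notation. Section~\ref{sec:examples} explains which kind of decomposition one can hope to define. Section~\ref{sec:logic} introduces \CMSO\ on connectivity systems, and Section~\ref{sec:main} proves the main result. Section~\ref{sec:outlook} discusses consequences and open problems. Section~\ref{sec:rec} derives the results on recognisability. The appendix contains the proofs of five auxiliary lemmas.

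\section{Preliminaries}\label{sec:prelim}

We write $[n]$ for $\{1,\dots,n\}$. Two sets \emph{overlap} if they intersect and neither contains the other. A family of sets is \emph{laminar} if no two of its members overlap.

A \emph{(connectivity) system} $\cS=(E,\kappa)$ consists of a finite non-empty set $E$ and a function $\kappa\colon 2^E\to\mathbb N$ with $\kappa(\emptyset)=0$, $\kappa(X)=\kappa(E\sm X)$, and
\begin{equation}\label{eq:sub}
 \kappa(X\cap Y)+\kappa(X\cup Y)\le\kappa(X)+\kappa(Y)
\end{equation}
for all $X,Y\subseteq E$. We call $\kappa(X)$ the \emph{order} of $X$. Applying \eqref{eq:sub} to $X$ and $E\sm Y$ gives
\begin{equation}\label{eq:posi}
 \kappa(X\sm Y)+\kappa(Y\sm X)\le\kappa(X)+\kappa(Y).
\end{equation}
In particular, each of $X\cap Y$, $X\cup Y$, $X\sm Y$ has order at most $\kappa(X)+\kappa(Y)$. For a partition $\cP$ of $E$, the \emph{contraction} $\cS/\cP$ is the system on the set $\cP$ in which a set of parts has the order of its union. We identify a set of parts with its union.

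A \emph{branch decomposition} of $\cS$ is a tree with leaf set $E$ whose inner nodes have degree~$3$. Each edge splits $E$ into two \emph{sides}. The \emph{branch-width} of $\cS$ is the least $k$ for which some branch decomposition has only sides of order at most $k$; it is $0$ if $|E|=1$. It bounds the order of every singleton.

A set $X\subseteq E$ is \emph{$w$-narrow} if there is a sequence of distinct elements of $E$ that includes all elements of $X$ and whose initial segments all have order at most $w$. Subsets of $w$-narrow sets are $w$-narrow. The \emph{path-width} of $\cS$ is the least $w$ such that $E$ is $w$-narrow.

A \emph{decomposition} of a non-empty set $C\subseteq E$ is a laminar family $\cL$ of non-empty subsets of $C$ that includes $C$ and all its singletons. Its members are called \emph{nodes}, and those with at least two elements are \emph{inner} nodes. The \emph{children} of an inner node $U$ are the maximal nodes properly contained in $U$. There may be arbitrarily many of them. The \emph{width} of $\cL$ is the maximum order of a union of children of a single node. If $C=E$, we let $\cP_U$ be the partition of $E$ into the children of $U$ and, unless $U=E$, the set $E\sm U$. The contraction $\cS/\cP_U$ is the \emph{torso} of $U$. By symmetry of $\kappa$, the width of $\cL$ is the maximum order of a set in a torso.

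Fix a finite field $\FF$. A \emph{weighted graph} is a finite non-empty set $V$ with a weight function $A\colon V^2\to\FF$. We regard it both as a matrix and as a structure with one binary relation for each element of $\FF$. Undirected graphs are the symmetric matrices over $\FF_2$ with zero diagonal, and a sufficiently large field accommodates any finite signature of unary and binary relations. The function
\[
 \kappa_A(X):=\rk A[X,V\sm X]+\rk A[V\sm X,X]
\]
makes $V$ a connectivity system. A class of weighted graphs has \emph{bounded clique-width} if and only if these systems have bounded branch-width \cite{OS,KR}; the reader may take this as the definition.

We assume familiarity with \MSO\ (cf.\ \cite{CEbook}). The logic \CMSO\ has additional atoms $|X|\equiv a \pmod m$ for constants $a,m$. An \MSO\ sentence using an extra linear order is \emph{order-invariant} if its truth value in a finite structure never depends on the choice of this order. A formula $\varphi(X,\bar Z)$, with given values for the set parameters $\bar Z$, \emph{defines} the family of all sets $X$ that satisfy it.

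\section{Branch Decompositions Are Not Definable}\label{sec:examples}

The next two examples explain why our theorem needs both parameters and nodes with many children.

\begin{example}
Consider a cycle of prime length $n$. A decomposition defined without parameters is invariant under rotation. The children of its root form a rotation-invariant partition with at least two parts, so they are singletons. The width therefore grows with $n$, although cycles have bounded clique-width.
\end{example}

\begin{example}
Consider a formula with $\ell$ set parameters and an edgeless graph with more than $2^{\ell+1}$ vertices. Some three vertices belong to exactly the same parameters, so permuting them preserves the defined family. If this family were a decomposition with two children at each inner node, some node would contain exactly two of the three vertices. It would overlap its own image under a transposition, which is impossible.
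\end{example}

\section{Monadic Second-Order Logic on Connectivity Systems}\label{sec:logic}

In a formula for connectivity systems, variables range over elements and subsets of $E$. Besides equality, membership and, for \CMSO, modulo counting, there are atoms $\kappa(X)\le i$ for constants $i\in\mathbb N$. In a weighted graph, $\kappa_A(X)\le i$ is a statement about submatrices of bounded size. Hence these formulas translate into ordinary \CMSO\ formulas for weighted graphs.

Our first lemma allows us to guess labels for the nodes of a definable decomposition.

\begin{lemma}\label{lem:labels}
For every \CMSO\ formula $\varphi(X,\bar Z)$ there is a \CMSO\ formula $\varphi'(X,\bar Z,\bar Y)$ with the following property. If $\varphi$ defines a decomposition $\cL$ of $E$, then, as $\bar Y$ varies, $\varphi'$ defines exactly the subfamilies of $\cL$.
\end{lemma}

A class $\mathsf C$ of systems \emph{reduces to} a class $\mathsf D$ if there is a single \CMSO\ formula that defines in every system of $\mathsf C$, for suitable parameters, a decomposition of $E$ whose torsos all belong to $\mathsf D$.

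\begin{lemma}\label{lem:compose}
If $\mathsf C$ reduces to $\mathsf D$, and $\mathsf D$ reduces to $\mathsf D'$, then $\mathsf C$ reduces to $\mathsf D'$.
\end{lemma}

Both lemmas are proved in Appendix~\ref{app:logic}.

\section{A Definable Decomposition for Bounded Branch-Width}\label{sec:main}

\begin{theorem}\label{thm:main}
For every $k\ge1$ there is a \CMSO\ formula $\varphi_k(X,\bar Z)$ that defines in every connectivity system of branch-width at most $k$, for suitable parameters $\bar Z$, a decomposition of $E$ of width at most $6k\cdot17^{k+1}$. The formula can be computed from $k$.
\end{theorem}

We obtain the theorem by composing reductions between the following classes of systems.
\begin{itemize}
\item $\Br(k,j,w)$: the branch-width is at most $k$, and for every set $X$ of order less than $j$, at least one of $X$ and $E\sm X$ is $w$-narrow.
\item $\Pa(w)$: the path-width is at most $w$.
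\item $\Fl(w)$: all sets have order at most $w$.
\end{itemize}

\begin{lemma}\label{lem:step}
For $0\le j\le k\le w$, the class $\Br(k,j,w)$ reduces to $\Br(k,j+1,17w)$.
\end{lemma}

\begin{lemma}\label{lem:path}
For every $k$, the class $\Pa(k)$ reduces to $\Fl(2k)$.
\end{lemma}

We also need two simple properties of narrow sets, proved in Appendix~\ref{app:main}.

\begin{lemma}\label{lem:narrow}
\textup{(a)} The union of a $w$-narrow and a $w'$-narrow set is $(w+w')$-narrow.

\noindent\textup{(b)} Let $X_0\subseteq\dots\subseteq X_m$ be sets of order at most $j$ such that every $X_{i+1}\sm X_i$ is $w$-narrow. Then $X_m\sm X_0$ has a linear order whose initial segments all have order at most $w+3j$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The systems of branch-width at most $k$ form the class $\Br(k,0,k)$. By Lemmas~\ref{lem:step} and~\ref{lem:compose}, it reduces to $\Br(k,k+1,w)$ for $w:=17^{k+1}k$.

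We claim that $\Br(k,k+1,w)\subseteq\Pa(3w)$. Take a system in the former class with $|E|\ge2$, and a branch decomposition whose sides have order at most $k$. Every edge has a $w$-narrow side. If all sides are $w$-narrow, then $E$ is a union of two $w$-narrow sets. Otherwise, let $X$ be an inclusion-minimal side that is not $w$-narrow. It is not a singleton, so it is the union of two smaller sides. These two sides and $E\sm X$ are $w$-narrow and cover $E$. In both cases, $E$ is $3w$-narrow.

By Lemma~\ref{lem:path}, $\Pa(3w)$ reduces to $\Fl(6w)$. A last application of Lemma~\ref{lem:compose} gives the theorem. All constructions are effective.
\end{proof}

\subsection{Raising the Connectivity}

A non-empty set $X$ is \emph{titanic} if it is not the union of three pairwise disjoint, possibly empty sets of order less than $\kappa(X)$. Singletons are titanic. The following lemma is due to Hlin\v en\'y and Oum \cite{HO}; Appendix~\ref{app:main} includes a proof.

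\begin{lemma}\label{lem:titanic}
Let $\cS$ have branch-width at most $k$, and let $\cP$ be a partition of $E$ into titanic sets of order at most $k$. Then $\cS/\cP$ has branch-width at most $k$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
Let $\cS=(E,\kappa)\in\Br(k,j,w)$. If $\cS$ already belongs to $\Br(k,j+1,17w)$, we use the decomposition consisting of $E$ and the singletons. Otherwise, there is a set $R$ of order at most $j$ such that neither $R$ nor $R':=E\sm R$ is $3w$-narrow. Our formula has $R$ as its only parameter, and $R=\emptyset$ signals the first case.

Call a set \emph{thin} if it is $w$-narrow and has order less than $j$. By assumption, a set of order less than $j$ is thin or has a thin complement. A set is \emph{weak} if it is covered by at most three thin sets, and \emph{strong} otherwise. Thus $\emptyset$ is weak, and supersets of strong sets are strong. Weak sets are $3w$-narrow, so $R$ and $R'$ are strong. Moreover,
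\begin{equation}\label{eq:thin}
 \text{if $\kappa(X)<j$ and $E\sm X$ is strong, then $X$ is thin.}
\end{equation}
In particular, every strong subset of $R$ or of $R'$ has order at least $j$, and $\kappa(R)=j$.

\begin{claim}\label{cl:thin}
A set $X$ is thin if and only if $\kappa(X)<j$ and $\kappa(X\cap R)<j$.
\end{claim}
\begin{claimproof}
Let $X$ be thin. The set $X\cup R$ is strong, and its complement $R'\sm X$ is not thin, since otherwise $R'$ would be weak. Hence $\kappa(X\cup R)\ge j$, and \eqref{eq:sub} gives $\kappa(X\cap R)\le\kappa(X)<j$.

Conversely, suppose that $X$ satisfies both inequalities but is not thin. Then $E\sm X$ is thin, so $\kappa(R\sm X)<j$ by the first part. By \eqref{eq:thin}, both $X\cap R$ and $R\sm X$ are thin. So $R$ is weak, a contradiction.
\end{claimproof}

It follows that being strong is \MSO-definable from $R$. We now describe the decomposition inside $R$; the construction inside $R'$ is the same. Let
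\[
 \cZ:=\{X\subseteq R:\kappa(X)\le j\}.
\]
Since strong subsets of $R$ have order at least $j$, inequalities \eqref{eq:sub} and \eqref{eq:posi} give three uncrossing rules for $X,Z\in\cZ$.
\begin{itemize}
\item[(U1)] If $X\cup Z$ is strong, then $X\cap Z\in\cZ$.
\item[(U2)] If $X\cap Z$ is strong, then $X\cup Z\in\cZ$.
\item[(U3)] If $Z\sm X$ is strong, then $X\sm Z\in\cZ$.
\end{itemize}
A \emph{core} is a non-empty set $Y\in\cZ$ such that $Y\sm Z$ is strong for every $Z\in\cZ$ with $Z\subsetneq Y$. Taking $Z=\emptyset$ shows that cores are strong.

\begin{claim}\label{cl:cores}
\textup{(a)} If $Y$ is a core and $Z\in\cZ$, then $Y\sm Z$ is empty or strong.

\noindent\textup{(b)} If two cores $Y,Y'$ intersect, then $Y\cap Y'$ is strong and $Y\cup Y'$ is a core. If they overlap, then $Y\cap Y'$ and $Y\sm Y'$ belong to $\cZ$.

\noindent\textup{(c)} For every $X\in\cZ$ there is a chain $X^\circ=X_0\subseteq\dots\subseteq X_m=X$ in $\cZ$ with weak differences $X_{i+1}\sm X_i$ such that $X^\circ$ is empty or a core, and $X^\circ$ contains every core contained in $X$.
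\end{claim}
\begin{claimproof}
(a) By (U1), $Y\cap Z\in\cZ$. Now apply the definition of a core to this set.

(b) By \eqref{eq:posi}, one of the two differences, say $Y\sm Y'$, is in $\cZ$. It is a proper subset of $Y$, so $Y\cap Y'$ is strong. By (U2), $Y\cup Y'\in\cZ$. A set $Z\in\cZ$ with $Z\subsetneq Y\cup Y'$ misses an element of $Y$ or of $Y'$, and hence, by (a), a strong set. So $Y\cup Y'$ is a core. If the cores overlap, both differences are strong by (a), and the last assertion follows from (U1) and (U3).

(c) As long as the current set is neither empty nor a core, we can remove a non-empty weak set from it and stay in $\cZ$. By (a), such a step removes no element of a core contained in the current set.
\end{claimproof}

A core is \emph{rigid} if it overlaps no core. Let $\cL$ consist of $E$, $R$, $R'$, the singletons, the rigid cores inside $R$, and the rigid cores inside $R'$. This is a decomposition of $E$, and it is \MSO-definable from $R$ by Claim~\ref{cl:thin}. We have to show that its torsos belong to $\Br(k,j+1,17w)$. The torso of $E$ has two elements of order $j$, so this is clear for $E$. By symmetry, it remains to consider an inner node $U\subseteq R$. Note that $U$ is strong and has order $j$.

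\begin{claim}
The torso of $U$ has branch-width at most $k$.
\end{claim}
\begin{claimproof}
We check the hypothesis of Lemma~\ref{lem:titanic}. All parts of $\cP_U$ have order at most $k$. A child of $U$ is a singleton or a core. If a core were the union of three sets of order less than $j$, these would be thin by \eqref{eq:thin}, and the core would be weak. If $E\sm U$ were the union of three such sets, these would be thin by \eqref{eq:thin} because $U$ is strong, and $R'$ would be weak. So all parts are titanic.
\end{claimproof}

Call a subset of $U$ \emph{whole} if it is a union of children of $U$. For a whole set, \emph{narrow in the torso} refers to the system $\cS/\cP_U$. Let $\cC$ be the family of cores that are properly contained in $U$ and are not contained in any child of $U$. Every member of $\cC$ is whole, because the children of $U$ are singletons or rigid cores.

\begin{claim}\label{cl:peel}
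Let $X\in\cZ$ be whole. Then $X\sm X^\circ$ is whole and $6w$-narrow in the torso. If $X^\circ\notin\cC\cup\{U\}$, then $X$ is $7w$-narrow in the torso.
\end{claim}
\begin{claimproof}
Every child in $X$ that is a core lies in $X^\circ$. Hence $X\sm X^\circ$ consists of singleton children, and all its subsets are whole. Weak sets are $3w$-narrow in $\cS$. By Claim~\ref{cl:cores}(c) and Lemma~\ref{lem:narrow}(b), the set $X\sm X^\circ$ has a linear order whose initial segments have order at most $3w+3j\le6w$. This order is also a witness in the torso. If $X^\circ\notin\cC\cup\{U\}$, then the whole set $X^\circ$ is empty or a single child, and we apply Lemma~\ref{lem:narrow}(a).
\end{claimproof}

Every separation of the torso has a whole side. So it suffices to show, for every whole set $X\in\cZ$, that $X$ or its complement is $17w$-narrow in the torso.

\paragraph{Case 1:} $\cC=\emptyset$. If $X=U$, its complement is a single element of the torso. Otherwise $X^\circ\neq U$, and Claim~\ref{cl:peel} applies.

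\paragraph{Case 2:} $\cC\neq\emptyset$. We show that $U$ itself is $17w$-narrow in the torso. The \emph{overlap component} of a core $Y$ consists of the cores reachable from $Y$ by a sequence of cores in which consecutive members overlap.

\begin{claim}\label{cl:component}
Every $Y\in\cC$ overlaps some core. Its overlap component is contained in $\cC$ and has union $U$.
\end{claim}
\begin{claimproof}
A rigid core properly contained in $U$ lies in a child of $U$. Hence $Y$ is not rigid. Let $Y'$ be any core overlapping $Y$. It meets $U$ and does not contain $U$. Since $U$ is $R$ or a rigid core, $Y'\subsetneq U$. Furthermore, $Y'$ lies in no child, because $Y$ is whole. So $Y'\in\cC$, and by induction the component is contained in $\cC$.

Its union $W$ is a core by Claim~\ref{cl:cores}(b). Let $Y''$ be a core that meets $W$ and is not contained in $W$. It does not belong to the component, so it overlaps no member, and thus contains every member that it meets. As the component is connected, $Y''\supseteq W$. Hence $W$ is rigid. It is contained in $U$ but in no child of $U$, so $W=U$.
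\end{claimproof}

Fix an inclusion-minimal $Y_0\in\cC$. It overlaps some $Y'\in\cC$. The sets $Y_0\cap Y'$ and $Y_0\sm Y'$ are whole, belong to $\cZ$, and contain no member of $\cC$. By Claim~\ref{cl:peel}, $Y_0$ is $14w$-narrow in the torso. Choose a maximal chain
\[
 Y_0=Z_1\subsetneq Z_2\subsetneq\dots\subsetneq Z_m=U
\]
of whole members of $\cZ$ from $Y_0$ to $U$, and consider a difference $D:=Z_{i+1}\sm Z_i$.

\begin{claim}\label{cl:nosplit}
Every $Y\in\cC$ contains $D$ or is disjoint from $D$.
\end{claim}
\begin{claimproof}
Suppose that $Y\in\cC$ meets $D$ without containing it. We first show that $Y\subseteq D$.

Assume that $Y$ meets $Z_i$. We check that $Y\cap Z_i$ is strong. If $Y$ meets $Y_0$, this follows from Claim~\ref{cl:cores}(b). Otherwise $Z_i\sm Y\supseteq Y_0$ is strong, so $Y\sm Z_i\in\cZ$ by (U3), and $Y\cap Z_i$ is strong because $Y$ is a core. By (U2) and (U1), the whole set $(Y\cup Z_i)\cap Z_{i+1}$ belongs to $\cZ$. It lies strictly between $Z_i$ and $Z_{i+1}$, contradicting the maximality of the chain. Hence $Y\cap Z_i=\emptyset$.

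Assume next that $Y\not\subseteq Z_{i+1}$. Then $Y\sm Z_{i+1}$ is strong by Claim~\ref{cl:cores}(a), so $Z_{i+1}\sm Y\in\cZ$ by (U3). Again, this is a whole set strictly between $Z_i$ and $Z_{i+1}$. Hence $Y\subseteq D$.

A core overlapping $Y$ belongs to $\cC$ and also meets $D$ without containing it. By what we just proved, it lies in $D$. Inductively, the entire overlap component of $Y$ lies in $D$. As $D\neq U$, this contradicts Claim~\ref{cl:component}.
\end{claimproof}

The members of $\cC$ cover $U$, so one of them contains $D$. Let $Y$ be an inclusion-minimal such member, and let $Y'\in\cC$ overlap it. By Claim~\ref{cl:nosplit}, $D$ is contained in one of $Y\cap Y'$ and $Y\sm Y'$. Call this set $X$. It is a whole member of $\cZ$ and a proper subset of $Y$. If $X^\circ\notin\cC$, then $X$ is $7w$-narrow in the torso by Claim~\ref{cl:peel}. If $X^\circ\in\cC$, then $X^\circ$ does not contain $D$, by the choice of $Y$. Claim~\ref{cl:nosplit} then yields $D\subseteq X\sm X^\circ$, and the latter set is $6w$-narrow in the torso.

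Thus all differences of the chain $\emptyset\subsetneq Z_1\subsetneq\dots\subsetneq Z_m$ are $14w$-narrow in the torso. Lemma~\ref{lem:narrow}(b), applied in the torso, shows that $U$ is $17w$-narrow there.
\end{proof}

\subsection{Systems of Bounded Path-Width}

In a partial order, pairs $x_1<y_1,\dots,x_m<y_m$ are \emph{independent} if any two elements from different pairs are incomparable. A \emph{layering} is an ordered partition into non-empty \emph{layers} such that $x<y$ implies that $x$ is in an earlier layer than $y$. We identify it with the relation ``$x$ is in an earlier layer than $y$''.

\begin{lemma}\label{lem:layers}
For every $m\ge1$ there is an \MSO\ formula that defines, for suitable set parameters, a layering of every finite partial order without $m$ independent pairs.
\end{lemma}

The proof splits the order along a longest chain; see Appendix~\ref{app:main}.

\begin{proof}[Proof of Lemma~\ref{lem:path}]
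By downward induction on $j=k+1,k,\dots,0$, we construct an \MSO\ formula $\pi_j(X,B,C,\bar Z)$ with the following property.
\begin{quote}
Let $B,C\subseteq E$ be disjoint, $C\ne\emptyset$, and put $f(S):=\kappa(B\cup S)$ for $S\subseteq C$. Suppose that $f(S)\ge j$ for all $S$, and that $C$ has a linear order whose initial segments $P$, including $\emptyset$ and $C$, satisfy $f(P)\le k$. Then, for suitable subsets $\bar Z$ of $C$, the formula $\pi_j$ defines a decomposition of $C$ of width at most $2k$.
\end{quote}
The lemma is the case $j=0$, $B=\emptyset$, $C=E$. For $j=k+1$ the hypothesis cannot be met. So let $j\le k$, and fix $B$, $C$, and the linear order. The formula has no access to this order. The function $f$ is submodular, and \eqref{eq:posi} gives
\begin{equation}\label{eq:diff}
 \kappa(S\sm S')\le f(S)+f(S')\qquad\text{for }S,S'\subseteq C.
\end{equation}

Call $S\subseteq C$ \emph{tight} if $f(S)=j$. Tight sets are closed under union and intersection. For $x,y\in C$, write $x\preceq y$ if every tight set containing $y$ contains $x$. This is a definable preorder. Its equivalence classes, which we call \emph{blocks}, form a partial order. Every tight set is a down-set of $\preceq$. Conversely, every down-set other than $\emptyset$ and $C$ is a union of intersections of tight sets, and hence tight. Therefore $f(S)\le k$ for all down-sets $S$.

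\begin{claim}\label{cl:pairs}
The blocks do not contain $3k+1$ independent pairs.
\end{claim}
\begin{claimproof}
Let $X_1\prec Y_1,\dots,X_m\prec Y_m$ be independent pairs of blocks. Shrinking the pairs preserves independence, so we may assume that no block lies strictly between $X_i$ and $Y_i$. Let $N$ be the union of the blocks that lie below some $Y_i$ and do not occur in any of the pairs. By independence and the assumption just made, $N$ is a down-set. So are the sets $M_i$, where
\[
 N_i:=N\cup Y_1\cup\dots\cup Y_i\qquad\text{and}\qquad M_i:=N_i\cup X_1\cup\dots\cup X_i.
\]
Since $N_1$ is not a down-set, $f(N_1)\ge j+1\geq1$. For $1\le i<m$, the set $M_i$ is tight, $N_{i+1}\cap M_i=N_i$, and $N_{i+1}\cup M_i$ is not a down-set. Submodularity gives
\[
 f(N_{i+1})+j\ \ge\ f(N_i)+j+1.
\]
Hence $f(N_m)\ge m$. On the other hand, $Y:=Y_1\cup\dots\cup Y_m$ is the difference of the down-sets $M_m$ and $M_m\sm Y$, so $\kappa(Y)\le2k$ by \eqref{eq:diff}. Thus $m\le f(N_m)\le f(N)+\kappa(Y)\le3k$.
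\end{claimproof}

By Lemma~\ref{lem:layers}, we can define a layering $L_1,\dots,L_r$ of the blocks. We take as nodes the sets $L_1\cup\dots\cup L_i$, the layers $L_i$, and the blocks. For $i\ge2$, the node $L_1\cup\dots\cup L_i$ has the two children $L_1\cup\dots\cup L_{i-1}$ and $L_i$. Any union of blocks from $L_i$, taken together with all earlier layers, is a down-set. So every union of children arising at these nodes is a difference of two down-sets, and has order at most $2k$ by \eqref{eq:diff}.

It remains to decompose each block $D$ with $|D|\ge2$. Let $M$ be the set of elements strictly below $D$. For every initial segment $P$ of the fixed linear order,
\begin{equation}\label{eq:restrict}
 f\big(M\cup(P\cap D)\big)=f\big((P\cup M)\cap(M\cup D)\big)\le f(P\cup M)\le f(P)\le k.
\end{equation}
Here we use that $M$ is empty or tight, that $M\cup D$ is tight or equals $C$, and that, by submodularity, taking the union or intersection with a tight set never increases $f$.

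Let $d$ and $d'$ be the first and the last element of $D$ in the linear order, and let $C':=D\sm\{d,d'\}$. We add the nodes $D\sm\{d'\}$, $\{d\}$, $\{d'\}$, and, if it is non-empty, $C'$. Each of them has order at most $2k$ by \eqref{eq:diff} and \eqref{eq:restrict}, and the new inner nodes above $C'$ have two children each.

If $C'\neq\emptyset$, put $B':=B\cup M\cup\{d\}$. For $S\subseteq C'$, the set $M\cup\{d\}\cup S$ splits the block $D$ and is therefore not tight. Hence $\kappa(B'\cup S)\ge j+1$. Together with \eqref{eq:restrict}, this shows that $\pi_{j+1}$ applies to $B'$ and $C'$. It defines a decomposition of $C'$ of width at most $2k$, which we add.

Finally, all blocks can be treated at once. One parameter marks the elements $d$ of all blocks, and another marks the elements $d'$. Then $B'$ and $C'$ are definable from $D$. The parameters of $\pi_{j+1}$ for different blocks lie in disjoint sets, so we store their unions and recover them by intersecting with $C'$. This yields $\pi_j$.
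\end{proof}

\section{Applications and Outlook}\label{sec:outlook}

Theorem~\ref{thm:main} applies to any kind of structure whose connectivity function can be compared with constants in \CMSO. Section~\ref{sec:rec} carries this out for weighted graphs and for matroids. For graphs, we obtain a definable clique-width expression in which the arguments of commutative operations are left unordered.

One consequence concerns order-invariant \MSO. It is strictly stronger than \CMSO\ on finite structures \cite{GR}, while the two logics agree on graphs of bounded tree-width \cite{EFG}. Its model-checking problem is tractable on classes of bounded clique-width \cite{EHK}. Theorem~\ref{thm:rec} shows that on these classes the order adds nothing but modulo counting.

The bound on the clique-width cannot simply be dropped. A separation of bounded order in a square grid has a side of bounded size. It follows that each of the uncountably many classes of square grids is recognisable, whereas there are only countably many sentences.

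Two questions remain. First, can the width in Theorem~\ref{thm:main} be made linear in $k$, as it is in Lemma~\ref{lem:path}? Second, does Theorem~\ref{thm:rec} extend to relations of arity greater than two? Our method would need a submodular function that measures the clique-width of such structures.

\section{Application: Definability Equals Recognisability}\label{sec:rec}

A \emph{$p$-coloured graph} $H$ is a weighted graph with a colouring $c$ of its vertices by $[p]$. A \emph{$p$-context} $J$ is a possibly empty weighted graph in which each vertex $u$ carries two functions $a_u,b_u\colon[p]\to\FF$. The weighted graph $H\otimes J$ is the disjoint union of $H$ and $J$ with the additional weights $A[v,u]=a_u(c(v))$ and $A[u,v]=b_u(c(v))$ for $v$ in $H$ and $u$ in $J$.

Let $L$ be an isomorphism-closed class of weighted graphs. Write $H\sim_pH'$ if
\[
 H\otimes J\in L\iff H'\otimes J\in L\qquad\text{for all $p$-contexts }J.
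\]
The class $L$ is \emph{recognisable} if every $\sim_p$ has finitely many classes. This is \eqref{eq:fv} with $\alpha$ ranging over the classes of $\sim_p$. For undirected graphs, it is the Myhill--Nerode form of the usual notion of recognisability with respect to the clique-width operations (cf.\ \cite{CEbook,BGP}).

\subsection{Weighted Graphs}

\begin{theorem}\label{thm:rec}
For a class $L$ of weighted graphs of bounded clique-width, the following are equivalent.
\begin{enumerate}
\item[\textup{(1)}] $L$ is definable in \CMSO.
\item[\textup{(2)}] $L$ is definable in order-invariant \MSO.
\item[\textup{(3)}] $L$ is recognisable.
\end{enumerate}
For arbitrary classes $L$, we have $(1)\Rightarrow(2)\Rightarrow(3)$, and $(3)$ implies that for every $k$ some \CMSO\ sentence agrees with $L$ on all $A$ such that $\kappa_A$ has branch-width at most $k$.
\end{theorem}

We first describe how the children of one node interact. Two vertices of a set $P\subseteq V$ are \emph{twins outside $P$} if they have the same row in $A[P,V\sm P]$ and the same column in $A[V\sm P,P]$.

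\begin{lemma}\label{lem:flat}
Let $\cP$ be a partition of $V$ such that $\kappa_A(X)\le K$ for every union $X$ of parts, and let $p:=(2K+1)|\FF|^K$. Then there are $c\colon V\to[p]$ and $f\colon[p]^2\to\FF$ such that
\begin{enumerate}
\item[\textup{(a)}] $A[x,y]=f(c(x),c(y))$ whenever $x$ and $y$ lie in different parts, and
\item[\textup{(b)}] two vertices of a part $P$ that are twins outside $P$ have the same colour.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a largest non-singular submatrix $A[I,I']$ such that no part meets both $I$ and $I'$. Then $|I|=|I'|\le K$. Call a part \emph{exceptional} if it meets $I\cup I'$, and let $Q$ be the union of the at most $2K$ exceptional parts. Colour a vertex $x\notin Q$ by $(A[x,Q],A[Q,x])$. Colour a vertex of an exceptional part $P$ by $P$ together with its class of twins outside $P$. This needs at most $|\FF|^K$ colours on $V\sm Q$ and on each exceptional part, and it satisfies (b).

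Let $x,y$ lie in different parts. If one of them is in $Q$, then their colours determine $A[x,y]$ by construction. Otherwise, $A[I\cup\{x\},I'\cup\{y\}]$ is singular by maximality, so
\[
 A[x,y]=A[x,I']\cdot A[I,I']^{-1}\cdot A[I,y],
\]
where the right-hand side is $0$ if $I=\emptyset$. Again, the colours determine this value.
\end{proof}

For $g\colon[p]\to[p]$, let $g(H)$ be $H$ with its colours changed according to $g$. For $f\colon[p]^2\to\FF$, let $H\oplus_fH'$ be the disjoint union in which $A[x,y]=f(c(x),c(y))$ whenever $x,y$ come from different arguments. Up to isomorphism, $\oplus_f$ is associative and commutative.

A \emph{$p$-labelling} of a decomposition assigns an element of $\FF$ to each singleton, a function $f_U\colon[p]^2\to\FF$ to each inner node $U$, and a function $g_Y\colon[p]\to[p]$ to each node $Y$ other than the root. The \emph{value} of a singleton $\{x\}$ is the vertex $x$ with colour $1$ and its label as weight $A[x,x]$. The value of an inner node $U$ is the $\oplus_{f_U}$-sum, over its children $Y$, of $g_Y$ applied to the value of $Y$. The labelling \emph{generates} the value of the root, with colours ignored.

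\begin{lemma}\label{lem:generate}
Every decomposition of $(V,\kappa_A)$ of width at most $K$ has a $p$-labelling that generates $A$, for $p=(2K+1)|\FF|^K$.
\end{lemma}
\begin{proof}
For each inner node $U$, apply Lemma~\ref{lem:flat} to $\cP_U$ to obtain $c_U$ and $f_U$. For a singleton $Y=\{x\}$, use the label $A[x,x]$ and put $c_Y(x):=1$. Let $Y$ be a child of $U$. Vertices of $Y$ with the same $c_Y$-colour are twins outside $Y$, by (a) for $\cP_Y$ if $Y$ is an inner node, and trivially otherwise. By (b) for $\cP_U$, they have the same $c_U$-colour. So there is a $g_Y$ with $c_U=g_Y\circ c_Y$ on $Y$. By induction, the value of every node $U$ is $A[U,U]$ coloured by $c_U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rec}]
With a linear order, \MSO\ can count modulo any constant, so (1) implies (2).

Let $L$ be defined by an order-invariant sentence of quantifier rank $q$. Order $H\otimes J$ so that $H$ precedes $J$. The result is obtained from the disjoint union of the ordered structures $H$ and $J$ by a quantifier-free interpretation. By the Feferman--Vaught Theorem for \MSO\ \cite{Mak}, its rank-$q$ type is determined by the rank-$q$ types of these two ordered structures. Hence $p$-coloured graphs that can be ordered so as to have the same rank-$q$ type are $\sim_p$-equivalent. So (2) implies (3).

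Now let $L$ be recognisable and $k\geq1$. Let $K$ be the width bound of Theorem~\ref{thm:main}, and let $p$ be as in Lemma~\ref{lem:generate}. We call the finitely many classes of $\sim_p$ \emph{states}. A recolouring, or an $\oplus_f$-sum with a fixed graph, can be absorbed into a context. Therefore these operations are well defined on states, and each $\oplus_f$ makes the states a finite commutative semigroup. The state of $H$ also determines whether $H$ without its colours belongs to $L$; in this case we call the state \emph{accepting}.

Our sentence guesses parameters for $\varphi_k$ and checks that they define a decomposition. Using Lemma~\ref{lem:labels}, it guesses a $p$-labelling and a state for every node. It then verifies the following conditions.
\begin{enumerate}
\item[(i)] The labelling generates the input.
\item[(ii)] The state of each singleton is that of its value, and the state of each inner node $U$ is the $\oplus_{f_U}$-sum of the recoloured states of its children.
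\item[(iii)] The state of the root is accepting.
\end{enumerate}
For (i), the generated weight of a pair $x\ne y$ is $f_U$ applied to the colours of $x$ and $y$ in the value of the least node $U$ containing both. The colour of $x$ at $U$ is definable by guessing its colours at all nodes between $\{x\}$ and $U$ and checking them against the maps $g_Y$. For (ii), a sum in a finite commutative semigroup depends only on the multiplicities of the summands, counted up to a fixed threshold and modulo a fixed number. To count the children with a given recoloured state, we choose a set with one element from each of them. So all three conditions are expressible in \CMSO.

If the sentence holds, the guessed states are those of the values, and the input belongs to $L$. Conversely, let $A\in L$ and suppose that $\kappa_A$ has branch-width at most $k$. Then Theorem~\ref{thm:main} and Lemma~\ref{lem:generate} provide correct guesses. This proves the last assertion. If $k$ bounds the branch-width on all of $L$, the sentence defines exactly $L$, so (3) implies (1).
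\end{proof}

\subsection{Matroids}

Formulas for a matroid $M$ on $E$ use a set predicate for independence. If $r$ is the rank function, then $\lambda(X):=r(X)+r(E\sm X)-r(E)$ is a connectivity function, and we call its branch-width the branch-width of $M$. A \emph{standard representation} of $M$ is a weighted graph $A$ on $E$ with column matroid $M$ such that, for some $B\subseteq E$, the matrix $A[B,B]$ is the identity and all rows outside $B$ are zero. Every $\FF$-representable matroid has one. We call a class of $\FF$-representable matroids \emph{recognisable} if the class of standard representations of its members is recognisable.

\begin{corollary}\label{cor:matroid}
A class of $\FF$-representable matroids of bounded branch-width is recognisable if and only if it is definable in \CMSO.
\end{corollary}
\begin{proof}
Linear dependence of a set of columns of $A$ is expressible in \CMSO: guess the coefficients by $|\FF|$ sets, and evaluate the sum in each row by counting modulo the characteristic. Being a standard representation of some matroid is expressible too. So if the class of matroids is definable, then the class of its standard representations is definable, and hence recognisable.

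For the converse, let $A$ be a standard representation of $M$. Then $r(X)=|X\cap B|+\rk A[B\sm X,X\sm B]$. Adding this to the same identity for $E\sm X$ shows that $\lambda=\kappa_A$. Moreover, $\lambda(X)\le i$ is expressible in $M$: it says that the union of a basis of $X$ and a basis of $E\sm X$ becomes independent after deleting at most $i$ elements. We can therefore evaluate $\varphi_k$ in $M$ itself.

Take the sentence from the proof of Theorem~\ref{thm:rec} for the class of standard representations, and replace condition (i) by the requirement that the generated matrix has column matroid $M$. This is expressible, since the entries of that matrix are definable from the labels. If the new sentence holds, the generated matrix represents a member of the class, and this member is $M$. If $M$ belongs to the class, then any standard representation of $M$ provides correct guesses.
\end{proof}

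\begin{thebibliography}{99}\small
\bibitem{BGLS} S. van Bergerem, M. Grohe, C. Lenz, N. Schweikardt. A rank-preserving Gaifman normal form for first-order logic on weighted structures. arXiv:2609.37337, 2026.
\bibitem{BGP} M. Boja\'nczyk, M. Grohe, Mi. Pilipczuk. Definable decompositions for graphs of bounded linear cliquewidth. \emph{Log. Methods Comput. Sci.} 17(1), 2021.
\bibitem{BP} M. Boja\'nczyk, Mi. Pilipczuk. Definability equals recognizability for graphs of bounded treewidth. \emph{LICS} 2016.
\bibitem{CGKKK} R. Campbell, B. Guillon, M. M. Kant\'e, E. J. Kim, N. K\"ohler. CMSO-transducing tree-like graph decompositions. \emph{STACS} 2025.
\bibitem{CGKKO} R. Campbell, B. Guillon, M. M. Kant\'e, E. J. Kim, S. Oum. Recognisability equals definability for finitely representable matroids of bounded path-width. \emph{LICS} 2025.
\bibitem{CW} B. Clark, G. Whittle. Tangles, trees, and flowers. \emph{J. Combin. Theory Ser. B} 103, 2013.
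\bibitem{C1} B. Courcelle. The monadic second-order logic of graphs I: Recognizable sets of finite graphs. \emph{Inform. and Comput.} 85, 1990.
\bibitem{C5} B. Courcelle. The monadic second-order logic of graphs V: On closing the gap between definability and recognizability. \emph{Theoret. Comput. Sci.} 80, 1991.
\bibitem{CEbook} B. Courcelle, J. Engelfriet. \emph{Graph Structure and Monadic Second-Order Logic}. Cambridge University Press, 2012.
\bibitem{CMR} B. Courcelle, J. A. Makowsky, U. Rotics. Linear time solvable optimization problems on graphs of bounded clique-width. \emph{Theory Comput. Syst.} 33, 2000.
\bibitem{CE} W. H. Cunningham, J. Edmonds. A combinatorial decomposition theory. \emph{Canad. J. Math.} 32, 1980.
\bibitem{EHK} K. Eickmeyer, J. van den Heuvel, K. Kawarabayashi, S. Kreutzer, P. Ossona de Mendez, Mi. Pilipczuk, D. A. Quiroz, R. Rabinovich, S. Siebertz. Model-checking on ordered structures. \emph{ACM Trans. Comput. Log.} 21, 2020.
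\bibitem{EFG} M. Elberfeld, M. Frickenschmidt, M. Grohe. Order invariance on decomposable structures. \emph{LICS} 2016.
\bibitem{FV} S. Feferman, R. L. Vaught. The first order properties of products of algebraic systems. \emph{Fund. Math.} 47, 1959.
\bibitem{GR} T. Ganzow, S. Rubin. Order-invariant MSO is stronger than counting MSO in the finite. \emph{STACS} 2008.
\bibitem{GGRW} J. F. Geelen, A. M. H. Gerards, N. Robertson, G. P. Whittle. On the excluded minors for the matroids of branch-width $k$. \emph{J. Combin. Theory Ser. B} 88, 2003.
\bibitem{HO} P. Hlin\v en\'y, S. Oum. Finding branch-decompositions and rank-decompositions. \emph{SIAM J. Comput.} 38, 2008.
\bibitem{KR} M. M. Kant\'e, M. Rao. The rank-width of edge-coloured graphs. \emph{Theory Comput. Syst.} 52, 2013.
\bibitem{Mak} J. A. Makowsky. Algorithmic uses of the Feferman--Vaught Theorem. \emph{Ann. Pure Appl. Logic} 126, 2004.
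\bibitem{OS} S. Oum, P. Seymour. Approximating clique-width and branch-width. \emph{J. Combin. Theory Ser. B} 96, 2006.
\bibitem{OSW} J. Oxley, C. Semple, G. Whittle. The structure of the 3-separations of 3-connected matroids. \emph{J. Combin. Theory Ser. B} 92, 2004.
\bibitem{PQ} J.-C. Picard, M. Queyranne. On the structure of all minimum cuts in a network and applications. \emph{Math. Programming Stud.} 13, 1980.
\bibitem{RS} N. Robertson, P. D. Seymour. Graph minors X: Obstructions to tree-decomposition. \emph{J. Combin. Theory Ser. B} 52, 1991.
\end{thebibliography}

\appendix

\section{Details Omitted in Section~\ref{sec:logic}}\label{app:logic}

\begin{proof}[Proof of Lemma~\ref{lem:labels}]
Five set parameters encode a function $\omega\colon E\to\mathbb Z/5\mathbb Z$, and the sum $\omega(X)$ over a set $X$ is definable in \CMSO. Every residue modulo $5$ is a sum of two distinct non-zero residues. Working from the root downwards, we can therefore choose $\omega$ so that every inner node has exactly two children with non-zero sum, and these two sums differ. Call the child with the smaller sum in $\{1,2,3,4\}$ \emph{left} and the other one \emph{right}.

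For an inner node $U$, go to its right child and then to left children until a singleton $\{\rho(U)\}$ is reached. The map $\rho$ is definable: $\rho(U)$ is the unique element of the right child $Y$ of $U$ that lies in the left child of every inner node $U'\subseteq Y$ containing it. It is also injective. Indeed, if $\rho(U)=\rho(U')$ with $U'\subsetneq U$, this element would lie in both the left and the right child of $U'$.

A subfamily of $\cL$ is now encoded by two further parameters: the $\rho$-image of its inner nodes, and the union of its singletons. Adding the conjunct $\varphi$ ensures that every choice of parameters defines a subfamily of $\cL$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:compose}]
Let $\varphi$ and $\psi$ witness the two reductions, and let $\cL$ be the decomposition defined by $\varphi$ in a system of $\mathsf C$. For every inner node $U$, choose parameters for which $\psi$ defines a decomposition $\cL_U$ of the torso of $U$ with all torsos in $\mathsf D'$.

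Each of these parameters is a set of parts of $\cP_U$. We record at every child of $U$ to which parameters it belongs, and at $U$ to which parameters $E\sm U$ belongs. Every node receives a bounded amount of information, so Lemma~\ref{lem:labels} encodes all of it by boundedly many sets.

We can now evaluate $\psi$ in the torso of a given $U$. Element variables range over the parts of $\cP_U$, and set variables over unions of parts. Atoms $\kappa(X)\le i$ remain unchanged, and parts are counted by choosing one element from each. So $\cL_U$ is definable uniformly in $U$.

If $U\neq E$, we re-root the tree $\cL_U$ at its leaf $E\sm U$. That is, we replace every member containing this part by its complement and discard the empty set. This gives a decomposition of the set of children of $U$. Re-rooting does not change the partition at any surviving inner node, so it creates no new torsos. The union of all these families is a definable decomposition of $E$, and each of its torsos is isomorphic to a torso of some $\cL_U$.
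\end{proof}

\section{Details Omitted in Section~\ref{sec:main}}\label{app:main}

\begin{proof}[Proof of Lemma~\ref{lem:narrow}]
For (a), concatenate the two witnessing sequences and delete repetitions. Every initial segment is a union of initial segments of the two sequences.

For (b), list the differences one after the other, each in the order of its witnessing sequence. Every initial segment has the form $((X_i\cup P)\cap X_{i+1})\sm X_0$ with $\kappa(P)\le w$. Its order is at most $w+3j$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:titanic}]
Contracting one part leaves the other parts titanic and does not change their orders. So it suffices to contract a single titanic set $X\neq E$ of order at most $k$. Fix a branch decomposition whose sides have order at most $k$. Call a side $S$ \emph{heavy} if $\kappa(X\sm S)<\kappa(X)$. If $S$ is not heavy, then \eqref{eq:posi} gives $\kappa(S\sm X)\le\kappa(S)\le k$.

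Any two heavy sides intersect. Indeed, if $S,S'$ were disjoint and heavy, then \eqref{eq:posi}, applied to $X\sm S$ and $X\sm S'$, would give $\kappa(X\cap S)+\kappa(X\cap S')<2\kappa(X)$. Say $\kappa(X\cap S)<\kappa(X)$. Then $X\cap S$ and $X\sm S$ show that $X$ is not titanic.

Next, we choose a position for the contracted element such that every side pointing away from this position is not heavy. If there is no heavy side, we attach a new leaf to an arbitrary edge. Otherwise, let $S$ be an inclusion-minimal heavy side. If $S=\{x\}$, then $x\in X$ and no side avoiding $x$ is heavy, so we use the leaf $x$. If not, $S$ is the union of two smaller sides $S_1,S_2$. Since $X$ is titanic and $\kappa(X\sm S)<\kappa(X)$, we have, say, $\kappa(X\cap S_1)\ge\kappa(X)$. This means that $E\sm S_1$ is not heavy. We attach a new leaf to the edge with sides $S_1$ and $E\sm S_1$. Every other side pointing away from it is properly contained in $S$ or disjoint from $S$, and hence is not heavy.

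Finally, delete the remaining leaves in $X$, prune the tree, and suppress nodes of degree~$2$. Every edge of the resulting tree has the side $X$ or a side $S'\sm X$ for some non-heavy side $S'$. So all its sides have order at most $k$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:layers}]
We use induction on $m$. For $m=1$, the order is an antichain and forms a single layer. For $m>1$, take a longest chain $c_1<\dots<c_n$ as a parameter. For an element $x$ outside the chain, let $a(x)$ be the greatest $i$ with $c_i<x$, or $0$ if there is none. Let $b(x)$ be the least $i$ with $x<c_i$, or $n+1$ if there is none. Since $x$ cannot be inserted into the chain, $b(x)\ge a(x)+2$. For $i\in[n+1]$, put
\[
 U_i:=\{x: b(x)=i,\ a(x)\le i-3\},\qquad V_i:=\{x: b(x)=i,\ a(x)=i-2\}.
\]
The set $V_i$ is an antichain, because two comparable elements of it could replace $c_{i-1}$ and lengthen the chain. The elements of $U_i$ are incomparable with both $c_{i-2}$ and $c_{i-1}$. Hence $U_i$ does not contain $m-1$ independent pairs.

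Arrange the sets in the order
\[
 U_1,\ V_1,\ \{c_1\},\ U_2,\ V_2,\ \{c_2\},\ \dots,\ \{c_n\},\ U_{n+1},\ V_{n+1},
\]
omitting empty ones. This ordered partition is definable from the chain. The functions $a$ and $b$ are monotone, so $x<y$ implies that $x$ lies in an earlier set than $y$, or that both lie in the same $U_i$. We refine every $U_i$ by the layering given by the induction hypothesis. As the sets $U_i$ are disjoint, their parameters can be stored as unions.
\end{proof}

\end{document}
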